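# Gaussian Beam Superpositions in Rough Media: The Threshold of 3/2 Derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Gaussian beam is built from a ray and from the second derivatives of the medium along it. We show that these derivatives need not exist. For the semiclassical Schrödinger equation with a Lipschitz potential in $H^s$, $s>3/2$, almost every ray carries a Gaussian beam. The beams and their superpositions converge to the exact wave field in $L^2$, in the mean over the initial momentum or phase space point. This holds in any dimension and through caustics. The main step is an averaging estimate along the rays of the rough medium. It also shows that Newton's equation has a unique flow when the force is bounded and lies in $H^\alpha$, $\alpha>1/2$, which lowers the exponent $3/4$ of Champagnat and Jabin. Two counterexamples show that neither $3/2$ nor $1/2$ can be lowered.

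## 1. Introduction

High frequency methods replace a wave equation by ordinary differential equations along rays. We consider the Schrödinger equation

$$i\varepsilon u_t=-\frac{\varepsilon^2}{2}\Delta u+V(t,x)u,\qquad (t,x)\in(0,T]\times\mathbb R^n, \tag{1.1}$$

which is also the paraxial wave equation when $t$ is read as range. Its rays solve

$$\ddot X=F(t,X),\qquad (X,\dot X)(0)=\rho=(z,p), \tag{1.2}$$

with $F=-\nabla V$. A Gaussian beam is an approximate solution of width $\sqrt\varepsilon$ around one ray. Its shape obeys a Riccati equation driven by $\nabla^2V$, and it stays regular at caustics [23].

In smooth media the accuracy of the method has been studied in detail. Liu, Runborg and Tanushev [21] proved that superpositions of $k$-th order beams have error $O(\varepsilon^{k/2})$, regardless of dimension and caustics. Later work treats the optimal rate for first order beams [26], Sobolev and pointwise errors [22, 18], and more general superpositions [20]. The authors of [21] remark that their smoothness assumption can be relaxed, but do not determine how far.

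Two derivatives look like the natural limit. Wave packet parametrices are available for $C^{1,1}$ coefficients [24, 25], and Wigner measures follow the classical flow for $C^{1,1}$ potentials [19]. If one accepts statements about almost every ray, (1.2) is well posed for $F\in W^{1,1}$ or $BV$ [11, 5, 1]. The classical limit then holds after averaging over initial states [3, 14]. These results still ask that $\nabla^2V$ be a measure. The closest work below that level is by Champagnat and Jabin [8], who constructed the flow for time independent $F\in H^{3/4}\cap L^\infty$; see also [17]. To our knowledge this is the best general exponent so far, and convergence of Gaussian beams has not been proved for any of these classes below $C^{1,1}$.

We show that the threshold is $3/2$ derivatives of $V$. Assume that $V$ is real and

$$V\in L^\infty([0,T];W^{1,\infty}(\mathbb R^n))\cap L^2([0,T];H^s(\mathbb R^n)),\qquad \tfrac32<s\le2. \tag{1.3}$$

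The upper bound on $s$ is only a normalization. Every compactly supported $V(x)\in C^{1,\delta}$ with $\delta>1/2$ is admissible. Let $U(t,t')$ be the unitary propagator of (1.1), and $U(t)=U(t,0)$. We use the initial data

$$g_\rho(x)=(\pi\varepsilon)^{-n/4}e^{ip\cdot(x-z)/\varepsilon-|x-z|^2/2\varepsilon},\qquad u_\xi(x)=A(x)e^{i(\Phi(x)+\xi\cdot x)/\varepsilon},$$

where $A\in C_0^\infty$, $\Phi$ is smooth and real, and $\xi\in\mathbb R^n$. Our main result follows.

**Theorem 1.** *Assume (1.3) and put $\gamma=(2s-3)/3$. There are increasing sets $\mathcal R_L\subset\mathbb R^{2n}$, $L\ge1$, independent of $\varepsilon$ and of the data, with $|K\setminus\mathcal R_L|\le C_K/L$ for every compact $K$. Every ray starting in $\mathcal R_L$ carries the first order Gaussian beams of Section 2.3. For $0<\varepsilon\le1$ and $0\le t\le T$ the following hold, with $C$ independent of $\varepsilon$, $t$ and $L$.*

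*(a) The beam $v_\rho$ with initial value $g_\rho$ satisfies*

$$\Big(\int_{K\cap\mathcal R_L}\|U(t)g_\rho-v_\rho(t)\|_{L^2}^2\,d\rho\Big)^{1/2}\le e^{CL}\varepsilon^{\gamma/4}.$$

*(b) The superposition $u^L_{GB}$ over physical space, defined in (2.12), satisfies*

$$\Big(\int_{|\xi|\le1}\|U(t)u_\xi-u^L_{GB}(t;\xi)\|_{L^2}^2\,d\xi\Big)^{1/2}\le CL^{-1/2}+e^{CL}\varepsilon^{\gamma/4}.$$

With $L=c\log(1/\varepsilon)$ and $c$ small, both errors tend to zero. The superposition is that of [21], with the rays outside $\mathcal R_L$ left out. The average over $\xi$ is taken because the rays of a single initial phase form a null set, on which (1.2) need not make sense. We do not claim that the rates are optimal.

The rays are provided by our second result, in which $F$ need not be a gradient.

**Theorem 2.** *Let $F\in L^\infty([0,T]\times\mathbb R^n)\cap L^2([0,T];H^\alpha(\mathbb R^n))$ with $\alpha>1/2$.*

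*(a) The flows of the smoothed forces of Section 2.1 converge almost everywhere to a measure preserving flow $S_t$, whose trajectories solve (1.2). For every $R$ and every integer $k\ge T$, the maps $S_t$ are Lipschitz with constant $e^{Ck}$ on $\{|p|\le R\}$ minus a set of measure $Ck^{-2}$.*

*(b) For bounded, compactly supported initial data, the Liouville equation*

$$\partial_tf+p\cdot\nabla_xf+F\cdot\nabla_pf=0 \tag{1.4}$$

*has exactly one bounded, compactly supported weak solution on $[0,T]$. It is the push-forward of the data by $S_t$.*

Both exponents are sharp, already for time independent media.

**Theorem 3.** *Let $n\ge2$, $T=2$ and $K=\{|z+e_1|\le\frac1{10},\ |p-e_1|\le\frac1{10}\}$.*

*(a) There are a compactly supported $V(x)$, which belongs to $C^s\cap H^s$ for all $s<3/2$, a constant $c>0$ and a sequence $\varepsilon_j\to0$ with the following property. For $\varepsilon=\varepsilon_j$, every $\rho\in K$ and every complex quadratic polynomial $Q$,*

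$$\|U(T)g_\rho-e^{Q}\|_{L^2}\ge c.$$

*(b) There is a bounded, compactly supported $F(x)$, which belongs to $H^\alpha$ for all $\alpha<1/2$, such that (1.4) has two different bounded, compactly supported solutions with the same initial data.*

The exponents have a simple origin. The part of $V$ at frequency $\nu$ has size $\nu^{-s}$. Integration along a typical straight line gains a factor $\nu^{-1/2}$, which is the dual form of the averaging lemma of [15]. This part should therefore contribute $\nu^{3/2-s}$ to the time integral of $\nabla^2V$. However, the rays are bent by the very field that is being averaged. If the force is treated as a source term, the gain drops to $\nu^{-1/4}$ [12], which corresponds to the exponent $3/4$. We recover almost the full gain by induction on frequency. To the accuracy $1/\nu$ that matters, most rays turn out to be determined by frequencies much lower than $\nu$.

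Section 2 states the averaging estimate and uses it to construct rays and beams. Section 3 proves Theorem 1. The averaging estimate is proved in Section 4, and the counterexamples are given in Section 5.

## 2. Construction of Gaussian Beams

Let $F$ be as in Theorem 2. We may assume $\alpha\le1$, and we put $\gamma=(2\alpha-1)/3\in(0,\frac13]$. For $F=-\nabla V$ we take $\alpha=s-1$. Constants may depend on $n$, $\gamma$, $T$, the norms of $F$ or $V$, the initial data, and a bound $R$ on the momenta. We write $D=-i\nabla$, $\langle y\rangle=(1+|y|^2)^{1/2}$, and $\|\cdot\|$ for the $L^2$ norm or the operator norm on $L^2$.

### 2.1 Ray Integrals

Fix a real, even $\chi\in C_0^\infty(\{|k|\le2\})$ equal to one on $\{|k|\le1\}$. The letters $\mu,\nu,\lambda$ denote numbers in $\{1,2,4,\dots\}$. Put

$$F^\mu=\chi(D_x/\mu)F,\qquad F^{1/2}=0,\qquad F_\nu=F^\nu-F^{\nu/2},$$

and likewise for $V$. Let $X^\mu(t;\rho)$ be the rays of $F^\mu$. Their flow $S^\mu$ preserves measure, and momenta change by at most a constant independent of $\mu$. Hence

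$$\int_{|p|\le R}|g(X^\mu(t;\rho))|^2\,d\rho\le C\|g\|^2. \tag{2.1}$$

For curves on an interval $J=[t_0,t_0+\tau]$ define $\|Y\|_J=\sup_J|Y|+\tau\sup_J|\dot Y|$ and

$$N_\nu[X]=\nu^{1+\gamma}\sup_{t\in J,\ y\in\mathbb R^n}\langle\nu y\rangle^{-n}\Big|\int_{t_0}^tF_\nu(r,X(r)+y)\,dr\Big|. \tag{2.2}$$

Controlling an ODE through integrals of its field along translates of a curve is an idea from the theory of regularization by noise [7].

**Lemma 1.** *For every multi-index $\beta$,*

$$\Big|\int_{t_0}^t\partial^\beta F_\nu(r,X+y)\,dr\Big|\le C_\beta N_\nu[X]\,\nu^{|\beta|-1-\gamma}\langle\nu y\rangle^n. \tag{2.3}$$

*If $\|Y\|_J\le1/\nu$, then $N_\nu[X+Y]\le CN_\nu[X]$ and*

$$\Big|\int_{t_0}^t\big(F_\nu(r,X+Y)-F_\nu(r,X)\big)\,dr\Big|\le CN_\nu[X]\,\nu^{-\gamma}\|Y\|_J. \tag{2.4}$$

*The constants depend only on $n$, $\beta$ and $\chi$.*

*Proof.* Let $I(t,y)$ be the integral in (2.2). Then $I=\chi(D_y/2\nu)I$, which is a convolution with a Schwartz function at scale $1/\nu$. This gives (2.3). By Fubini's theorem,

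$$\int_{t_0}^tF_\nu(r,X+Y+y)\,dr=I(t,Y(t)+y)-\int_{t_0}^t\nabla_yI(r,Y(r)+y)\,\dot Y(r)\,dr.$$

With (2.3) this bounds $N_\nu[X+Y]$. Setting $y=0$ and subtracting $I(t,0)$ gives (2.4). $\square$

All our positive results rest on the next theorem, which is proved in Section 4. In it, rays start at time $t_0$.

**Theorem 4.** *There is $c_0>0$ with the following property. For every $J=[t_0,t_0+\tau]\subset[0,T]$ with $\tau\le1$, there is a Borel function $G_J\ge0$ on $\mathbb R^{2n}$ such that*

$$\int_{|p|\le R}G_J(\rho)^2\,d\rho\le C\|F\|^2_{L^2(J;H^\alpha)}. \tag{2.5}$$

*If $\tau G_J(\rho)\le c_0$, then $X^\mu(\cdot\,;\rho)$ converges in $C^1(J)$ to a curve $X$, and*

1. *$N_\nu[X]\le CG_J(\rho)$ for all $\nu$;*
2. *$\|X^\mu(\cdot\,;\rho')-X\|_J\le C(d+\mu^{-1-\gamma})$ whenever $d=|z'-z|+\tau|p'-p|\le1/\mu$.*

*The constants do not depend on $J$.*

We call $\rho$ *regular for $J$* if $\tau G_J(\rho)\le c_0$. The theorem stays true, with the same $G_J$ and $C$, when $c_0$ is decreased.

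### 2.2 Rays: Proof of Theorem 2

*Existence.* Divide $[0,T]$ into $k\ge T$ intervals $J_i=[t_i,t_{i+1}]$ of length $\tau=T/k$, and let $D_0=\{|p|\le R\}$. Suppose that on a set $D_i$ the flows $S_t^\mu$ converge to a limit $S_t$ for $t\le t_i$, with error $O(\mu^{-1-\gamma})$. Let $D_{i+1}$ consist of those $\rho\in D_i$ for which $S_{t_i}\rho$ is regular for $J_i$. By part 2 of Theorem 4, the same convergence holds on $D_{i+1}$ up to time $t_{i+1}$.

By Fatou's lemma, the image under $S_{t_i}$ of Lebesgue measure on $D_i$ is at most Lebesgue measure. Chebyshev's inequality and (2.5) therefore give

$$|D_0\setminus D_k|\le C\tau^2\sum_i\|F\|^2_{L^2(J_i;H^\alpha)}\le Ck^{-2}. \tag{2.6}$$

As $k$ and $R$ are arbitrary, the flows converge almost everywhere. The same holds for any initial time.

Displacements are locally bounded, uniformly in $\mu$. Testing against continuous, compactly supported functions shows that $S_t$ preserves measure. The composition law of the flows then passes to the limit almost everywhere, by Lusin's theorem. The limit rays $X$ satisfy (2.1). Comparing with a fixed smooth $F^\lambda$, we find that $F^\mu(t,X^\mu)\to F(t,X)$ in $L^2_{loc}(dt\,d\rho)$. Thus almost every $X$ solves (1.2).

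Since $\sum_\nu\|F_\nu\|_{L^2_{t,x}}<\infty$, the series $\sum_\nu F_\nu(t,X(t))$ converges to $F(t,X(t))$ in $L^1(dt)$ for almost every ray. Under (1.3) the same is true of $V$. We discard the exceptional null sets from now on.

*Two regular rays.* Let $\rho,\rho'$ be regular for $J$, and let $Y$ be the difference of their rays. We expand $\dot Y(t)-\dot Y(t_0)$ in $\nu$. If $\nu\|Y\|_J\le1$, we use (2.4). Otherwise we bound the two ray integrals separately and use $\nu^{-1-\gamma}\le\nu^{-\gamma}\|Y\|_J$. The result is

$$\sup_J|\dot Y-\dot Y(t_0)|\le C\big(G_J(\rho)+G_J(\rho')\big)\|Y\|_J.$$

For small $c_0$ this implies $\|Y\|_J\le C(|Y(t_0)|+\tau|\dot Y(t_0)|)$, and hence

$$\sup_J|\dot Y-\dot Y(t_0)|\le C\big(G_J(\rho)+G_J(\rho')\big)\big(|Y(t_0)|+\tau|\dot Y(t_0)|\big). \tag{2.7}$$

Iterating over the $J_i$ gives the Lipschitz constant $e^{Ck}$ on $D_k$. This proves (a), a bound of the type known for Sobolev vector fields [10].

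*Uniqueness.* The push-forward of the data solves (1.4). Let $f$ be any bounded, compactly supported solution. After adding the push-forward of a large multiple of the indicator of a large ball, we may assume $f\ge0$. The superposition principle [2] says that a nonnegative solution of a continuity equation, with finite mass and integrable flux, is the family of time marginals of a finite measure on integral curves. So there is a finite measure $\mathsf m$ on solutions $Z$ of $\ddot Z=F(t,Z)$ such that $(Z,\dot Z)(t)$ has density $f(t)$. We show that almost every $Z$ is a trajectory of $S$.

For a dyadic subinterval $J$ of $[0,T]$ with $|J|\le1$, let $X_J$ be the ray that has the same data as $Z$ at the left endpoint. Put $e(J)=\sup_J|\dot Z-\dot X_J|$. Let $J_1,J_2$ be the halves of $J$, and let $\rho,\rho'$ be the data of $X_J$ and $X_{J_2}$ at the midpoint. They differ by at most $|J_1|e(J_1)$ in position and $e(J_1)$ in momentum. Set $\delta_J=|J_2|(G_{J_2}(\rho)+G_{J_2}(\rho'))$. If $\delta_J\le c_0$, then (2.7) gives

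$$e(J)\le(1+C\delta_J)\,e(J_1)+e(J_2).$$

Both $\rho$ and $\rho'$ have bounded densities under $\mathsf m$. Let $\delta_l$ be the maximum of $\delta_J$, and $e_l$ the sum of $e(J)$, over the intervals of generation $l$. By (2.5), $\int\delta_l^2\,d\mathsf m\le C4^{-l}$. Hence $\sum_l\delta_l<\infty$ for almost every $Z$, and there is $l_0(Z)$ with $e_{l_0}\le2e_l$ for all $l\ge l_0$.

On the other hand, $|Z-X_J|\le C|J|^2$ on $J$. For every $\mu$ we therefore have

$$\int e_l\,d\mathsf m\le\sum_J\int\!\!\int_J|F(t,Z)-F(t,X_J)|\,dt\,d\mathsf m\le C\|F-F^\mu\|_{L^2_{t,x}}+C\mu4^{-l}.$$

So the left side tends to zero as $l\to\infty$, and $e_{l_0}=0$ almost surely. By the composition law, $Z$ is a trajectory of $S$. $\square$

### 2.3 Beams and Their Superpositions

Now assume (1.3). With $N_\nu$ taken over $J=[0,T]$, define

$$\mathcal R_L=\{\rho:\ N_\nu[X(\cdot\,;\rho)]\le L\ \text{ for all }\nu\}. \tag{2.8}$$

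On $D_k$ we have $N_\nu[X]\le Ck\,c_0/\tau\le Ck^2$. Thus (2.6) gives $|K\setminus\mathcal R_L|\le C_K/L$. For $\rho\in\mathcal R_L$, (2.3) shows that the series

$$H(t)=\sum_\nu\int_0^t\nabla^2V_\nu(r,X(r))\,dr \tag{2.9}$$

converges uniformly, and that $|H|\le CL$. This continuous symmetric matrix takes the place of the time integral of the Hessian. With $P=\dot X$, the Gaussian beam is

$$v(t,x)=a(t)\exp\frac i\varepsilon\Big(\phi_0(t)+P\cdot(x-X)+\tfrac12(x-X)\cdot M(t)(x-X)\Big), \tag{2.10}$$

where

$$\dot\phi_0=\tfrac12|P|^2-V(t,X),\qquad M(t)=M(0)-\int_0^tM^2\,dr-H(t),\qquad \dot a=-\tfrac12a\operatorname{tr}M. \tag{2.11}$$

For smooth $V$ these are the usual equations. In general, $M+H$ solves the ordinary Riccati equation of the quadratic Hamiltonian $\frac12|\eta-H(t)y|^2$, whose coefficients are real and continuous. So if $M(0)$ is symmetric with positive definite imaginary part, $M$ exists on $[0,T]$ and keeps both properties.

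For the data $u_\xi$, let $v(t,x;z,\xi)$ be the beam with

$$\rho=(z,\nabla\Phi(z)+\xi),\quad \phi_0(0)=\Phi(z)+\xi\cdot z,\quad M(0)=\nabla^2\Phi(z)+iI,\quad a(0)=A(z).$$

The superposition is

$$u^L_{GB}(t,x;\xi)=(2\pi\varepsilon)^{-n/2}\int_{\{z:\ (z,\nabla\Phi(z)+\xi)\in\mathcal R_L\}}v(t,x;z,\xi)\,dz. \tag{2.12}$$

## 3. Error Estimates for Gaussian Beams

The residual of a beam in (1.1) need not be small enough for a direct use of the energy estimate, so we have to exploit its oscillation in time. Let $U^\lambda$ be the propagator of $V^\lambda$. Throughout this section $\mu$ and $\Lambda$ are the dyadic numbers with

$$\varepsilon^{-1/2}\le\mu<2\varepsilon^{-1/2},\qquad \varepsilon^{-2/3}\le\Lambda<2\varepsilon^{-2/3}.$$

We compare $U$ with $U^\mu$, and then $U^\mu$ with the beams.

### 3.1 The Phase Accumulated near a Ray

Let $X$ be a ray on $J$, and let $\phi_0$ and $H$ be integrated from the left endpoint $t_0$. For $\ell>0$ put

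$$(W_t\psi)(x)=\ell^{-n/2}e^{i(\phi_0+P\cdot(x-X))/\varepsilon}\,\psi\big((x-X)/\ell\big),$$

$$\Theta(t,y)=\frac1\varepsilon\int_{t_0}^t\big(V^\lambda(r,X+\ell y)-V(r,X)-\ell y\cdot\nabla V(r,X)\big)\,dr.$$

The operator $W_t$ is unitary. Direct differentiation gives

$$\Big(i\partial_t+\frac\varepsilon2\Delta-\frac{V^\lambda}\varepsilon\Big)W_te^{-i\Theta}\psi=W_te^{-i\Theta}\Big(i\partial_t-\frac{\varepsilon}{2\ell^2}(D-\nabla\Theta)^2\Big)\psi. \tag{3.1}$$

On the right, the potential enters only through its time integral.

**Lemma 2.** *Suppose that $N_\nu[X]\le L$ for all $\nu$, where $L\ge0$, and that $\lambda\ell\le2$. Then*

$$\Theta=\frac{\ell^2}{2\varepsilon}\,y\cdot Hy+\theta,\qquad |H|\le CL,\qquad |\partial_y^\beta\theta|\le C_\beta L\,\varepsilon^{-1}\lambda^{-2-\gamma}\langle y\rangle^{n+3}.$$

*Proof.* Let $I_\nu(y)=\int_{t_0}^tV_\nu(r,X+\ell y)\,dr$. By (2.3),

$$|\partial^\beta I_\nu|\le C_\beta L\,(\nu\ell)^{|\beta|}\nu^{-2-\gamma}\langle\nu\ell y\rangle^n\qquad(\beta\ne0).$$

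For $\nu\ge2$ this also holds with $\beta=0$, because $V_\nu=\nu^{-1}m(D/\nu)\cdot F_\nu$ for a fixed $m\in C_0^\infty$. Let $T_\nu$ be the quadratic Taylor polynomial of $I_\nu$ at $0$. Then

$$\varepsilon\theta=\sum_{\nu\le\lambda}(I_\nu-T_\nu)-\sum_{\nu>\lambda}T_\nu.$$

Each derivative of a term in the first sum is at most $C_\beta L(\nu/\lambda)^3\nu^{-2-\gamma}\langle y\rangle^{n+3}$. In the second sum the bound is $CL(\nu/\lambda)^2\nu^{-2-\gamma}\langle y\rangle^2$. Since $0<\gamma<1$, both sums are dominated by $\nu\approx\lambda$. $\square$

### 3.2 Removal of the Small Scales

For a family $w=(w_\omega)$ of functions indexed by a measure space, write $|||w|||^2=\int\|w_\omega\|^2d\omega$. Let $\Pi_R$ be the projection onto $|\varepsilon D|\le R$. We call $w$ *spread* if, for some $C$ and $R$ independent of $\varepsilon$,

$$|||w|||\le C,\qquad |||(1-\Pi_R)w|||\le C\varepsilon,\qquad \int|\langle w_\omega,f\rangle|^2d\omega\le C\varepsilon^n\|f\|^2\quad\text{for all }f.$$

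The last condition is the non-concentration hypothesis of [3]. Applying it to $f=B^*e_j$, with $(e_j)$ an orthonormal basis, gives

$$|||Bw|||\le C\varepsilon^{n/2}\|B\|_{HS} \tag{3.2}$$

for every Hilbert–Schmidt operator $B$. The families $(g_\rho)_{\rho\in K}$ and $(u_\xi)_{|\xi|\le1}$ are spread, by Plancherel's theorem and non-stationary phase.

**Theorem 5.** *If $w$ is spread, then $|||(U(t)-U^\mu(t))w|||\le C\varepsilon^{\gamma/4}$.*

*Proof.* We may replace $w$ by $\Pi_Rw$. We remove one dyadic frequency at a time, on time intervals whose length depends on the frequency. This device is familiar from Strichartz estimates for rough metrics [4].

*Step 1: momenta stay bounded.* Let $\lambda\le\Lambda$, and let $h\in\mathbb R^n$ with $|h|=1/\Lambda$. Then $e^{h\cdot D}V^\lambda e^{-h\cdot D}=V^\lambda(t,x-ih)$. Its imaginary part is at most $C/\Lambda$ in modulus, since $\nabla V^\lambda$ is bounded and of exponential type $2\lambda$. The energy estimate gives

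$$\|e^{h\cdot D}U^\lambda(t)\Pi_R\|\le e^{(R+CT)/(\varepsilon\Lambda)}.$$

Taking $h=\pm e_j/\Lambda$ and $R'=\sqrt n(R+CT+1)$, we get

$$\|(1-\Pi_{R'})U^\lambda(t)\Pi_R\|\le Ce^{-1/(\varepsilon\Lambda)}=O(\varepsilon^\infty). \tag{3.3}$$

*Step 2: frequencies above $\Lambda$.* At each time, $\varepsilon^{n/2}\|(V-V^\Lambda)\Pi_{R'}\|_{HS}=C\|V-V^\Lambda\|$. Duhamel's formula, (3.2) and (3.3) give

$$|||(U(t)-U^\Lambda(t))w|||\le C\varepsilon^{-1}\Lambda^{-s}+O(\varepsilon^\infty)\le C\varepsilon^\gamma.$$

*Step 3: one frequency on a short interval.* Let $\mu\le\lambda<\Lambda$, and set

$$\tau=\varepsilon^{-1}\lambda^{-2-\gamma}\le1,\qquad \ell^2=\varepsilon\tau=\lambda^{-2-\gamma}.$$

For $J=[t_0,t_1]$ with $|J|\le\tau$, let $B_J=U^{2\lambda}(t_1,t_0)-U^\lambda(t_1,t_0)$. Let $\psi_0=\pi^{-n/4}e^{-|y|^2/2}$, and let $g_\rho^\ell=W_{t_0}\psi_0$ be the packet of width $\ell$ at $\rho$. We claim that for almost every $\rho$

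$$\|B_Jg_\rho^\ell\|\le C\tau G_J(\rho). \tag{3.4}$$

This is trivial if $\tau G_J(\rho)>c_0$. Otherwise Theorem 4 and Lemma 2 give $|\partial^\beta\Theta|\le C_\beta\tau G_J\langle y\rangle^{n+3}$, both for $V^\lambda$ and for $V^{2\lambda}$. Insert the free solution $\psi=e^{i(t-t_0)\Delta/2\tau}\psi_0$ into (3.1). The right side has norm at most $CG_J$, and $\|(e^{-i\Theta}-1)\psi\|\le C\tau G_J$. So both propagators send $g^\ell_\rho$ to within $C\tau G_J$ of the same function $W_{t_1}\psi(t_1)$. This proves (3.4).

Now define

$$\Gamma=(2\pi\varepsilon)^{-n}\int_{|p|\le R'+1}\langle\,\cdot\,,g^\ell_\rho\rangle\, g^\ell_\rho\,d\rho.$$

This is a function of $\varepsilon D$. Its symbol is the indicator of $\{|p|\le R'+1\}$, convolved with a Gaussian probability density of width $\varepsilon/\ell\le C\varepsilon^{2/9}$. Hence $0\le\Gamma\le1$ and $\|(1-\Gamma)\Pi_{R'}\|=O(\varepsilon^\infty)$. From $\Gamma^2\le\Gamma$, (3.4) and (2.5),

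$$(2\pi\varepsilon)^n\|B_J\Gamma\|_{HS}^2\le\int_{|p|\le R'+1}\|B_Jg^\ell_\rho\|^2d\rho\le C\tau^2\|V\|^2_{L^2(J;H^s)}.$$

*Step 4: summation.* Divide $[0,t]$ into at most $1+T/\tau$ intervals $J$ of length at most $\tau$, with left endpoints $t_J$. By telescoping, unitarity, (3.2) and (3.3),

$$|||(U^{2\lambda}(t)-U^\lambda(t))w|||\le\sum_J|||B_JU^\lambda(t_J)w|||\le C\tau\sum_J\|V\|_{L^2(J;H^s)}+O(\varepsilon^\infty)\le C\tau^{1/2}.$$

Finally, $\sum_{\lambda\ge\mu}\varepsilon^{-1/2}\lambda^{-1-\gamma/2}\le C\varepsilon^{\gamma/4}$. $\square$

### 3.3 Beams in the Smoothed Medium

We pull the error of each beam back to time zero and show that it is concentrated near the starting point. This allows us to add the errors without any reference to caustics.

**Lemma 3.** *Let $\rho=(z,p)\in\mathcal R_L$ and $a(0)=1$. Let $M(0)$ lie in a compact set of symmetric matrices with positive definite imaginary part. Then $U^\mu(t)^{-1}v(t)-v(0)=r_1+r_2$, where*

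$$|r_1(x)|\le e^{CL}\varepsilon^{\gamma/2}\big\langle(x-z)/\sqrt\varepsilon\big\rangle^{-n-1},\qquad \|r_2\|\le e^{CL}\varepsilon^n.$$

*Proof.* We may assume $\phi_0(0)=0$. Use (3.1) on $[0,T]$ with $\ell=\sqrt\varepsilon$ and $\lambda=\mu$. Lemma 2 gives $|\partial^\beta\theta|\le C_\beta L\varepsilon^{\gamma/2}\langle y\rangle^{n+3}$. Write

$$\tfrac12(D-\nabla\Theta)^2=\tfrac12(D-Hy)^2+B(t).$$

Let $U_2$ be the propagator of the quadratic part. Its classical flow is linear, with norm at most $e^{CL}$, because in the variables $(Ly,\eta)$ the coefficients are $O(L)$. Conjugation by $U_2$ transforms $(y,D)$ exactly by this flow. In the norms $\|\psi\|_{(m)}=\sum_{|\beta|+|\beta'|\le m}\|y^\beta D^{\beta'}\psi\|$ we thus have

$$\|U_2\psi\|_{(m)}\le e^{C_mL}\|\psi\|_{(m)},\qquad \|B\psi\|_{(m)}\le C_mL^2\varepsilon^{\gamma/2}\|\psi\|_{(m+2n+6)}.$$

By (2.11), the function $\psi(t)=a\,e^{iy\cdot(M+H)y/2}$ equals $U_2(t,0)\psi(0)$, and

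$$v(t)=\varepsilon^{n/4}W_te^{-i\Theta}\big(e^{i\theta}\psi(t)\big).$$

Moreover, $\|(e^{i\theta}-1)\psi\|_{(m)}\le e^{C_mL}\varepsilon^{\gamma/2}$. Let $\widetilde U$ be the unitary propagator obtained from $U^\mu$ by the transformation $W_te^{-i\Theta}$. On Schwartz functions, (3.1) gives

$$\widetilde U(0,t)=U_2(0,t)+i\int_0^t\widetilde U(0,r)B(r)U_2(r,t)\,dr.$$

Iterate this identity $\lceil2n/\gamma\rceil$ times and apply it to $e^{i\theta}\psi(t)$. The terms free of $\widetilde U$ add up to $\psi(0)$ plus a function of size $e^{C_mL}\varepsilon^{\gamma/2}$ in each norm $\|\cdot\|_{(m)}$. This function yields $r_1$. The one remaining term has $L^2$ norm at most $e^{CL}\varepsilon^n$, and it yields $r_2$. $\square$

### 3.4 Proof of Theorem 1

The measure of $K\setminus\mathcal R_L$ was estimated in Section 2.3. Lemma 3 gives $\|U^\mu(t)g_\rho-v_\rho(t)\|\le e^{CL}\varepsilon^{\gamma/2}$ on $\mathcal R_L$. Together with Theorem 5, this proves (a).

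For (b), the error is at most

$$\|(U(t)-U^\mu(t))u_\xi\|+\|u_\xi-u^L_{GB}(0)\|+\|u_{GB}^L(0)-U^\mu(t)^{-1}u_{GB}^L(t)\|.$$

The first term is $O(\varepsilon^{\gamma/4})$ in $L^2(d\xi)$ by Theorem 5.

For the second term, the superposition over all $z$ differs from $u_\xi$ at time zero by $O(\varepsilon^{1/2})$ in $L^2$ [21, Section 3.3]. This is uniform in $\xi$, which enters only through the common factor $e^{i\xi\cdot x/\varepsilon}$. By Young's convolution inequality, the omitted beams contribute at most the $L^2$ norm of $A$ over the omitted $z$. The map $(z,\xi)\mapsto(z,\nabla\Phi(z)+\xi)$ preserves measure, so this norm is $O(L^{-1/2})$ in $L^2(d\xi)$.

By Lemma 3 and Young's inequality, the third term is at most

$$e^{CL}\big(\varepsilon^{\gamma/2}\|A\|_{L^2}+\varepsilon^{n/2}\|A\|_{L^1}\big).\qquad\square$$

## 4. Estimates of the Ray Integrals

We now prove Theorem 4. Fix $J=[t_0,t_0+\tau]$ with $\tau\le1$. From here on $\mu$ is again an arbitrary dyadic number. Let $\nu^*$ be the largest element of $\{\frac12,1,2,\dots\}$ that does not exceed $\frac12\nu^{1/(1+\gamma)}$. Then

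$$\nu^*\le\nu/2,\qquad (\nu^*)^{1+\gamma}\le\nu\le16(\nu^*)^{1+\gamma}.$$

We integrate $F_\nu$ along the rays of the much smoother force $F^{\nu^*}$, and define

$$a_\nu(\rho)=N_\nu[X^{\nu^*}(\cdot\,;\rho)],\qquad E_\mu=\{\rho:\ \tau a_\nu(\rho)\le c_0\ \text{ for all }\nu\le\mu\},$$

with $E_{1/2}=\mathbb R^{2n}$. These sets are closed and decreasing. The constant $c_0$ will be small in terms of $n$ and $\gamma$.

### 4.1 Stability of the Smoothed Rays

**Lemma 4.** *If $\rho\in E_\mu$, then*

$$\|X^\mu-X^{\mu/2}\|_J\le C_1\tau a_\mu\,\mu^{-1-\gamma}. \tag{4.1}$$

*Moreover, $\|X^\mu-X^{\nu^*}\|_J\le1/\nu$ and $N_\nu[X^\mu]\le Ca_\nu$ for all $\nu\le\mu$.*

*Proof.* Assume (4.1) at all frequencies below $\mu$. For $\nu\le\mu$, summation gives

$$\|X^{\mu/2}-X^{\nu^*}\|_J\le C_1c_0(\nu^*)^{-1-\gamma}\le16C_1c_0/\nu\le1/\nu, \tag{4.2}$$

provided $16C_1c_0\le1$. So $N_\nu[X^{\mu/2}]\le Ca_\nu$ by Lemma 1. The difference $Y=X^\mu-X^{\mu/2}$ has zero initial data, and

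$$\dot Y(t)=\int_{t_0}^tF_\mu(r,X^{\mu/2})\,dr+\sum_{\nu\le\mu}\int_{t_0}^t\big(F_\nu(r,X^{\mu/2}+Y)-F_\nu(r,X^{\mu/2})\big)\,dr.$$

Let $q(t)=\sup_{[t_0,t]}|Y|+\tau\sup_{[t_0,t]}|\dot Y|$. As long as $q(t)\le1/\mu$, (2.4) applies and gives

$$q(t)\le C_2\tau a_\mu\mu^{-1-\gamma}+C_2c_0\,q(t),$$

where $C_2$ depends on neither $C_1$ nor $c_0$. Take $C_1=2C_2$. Then $q(t)\le C_1\tau a_\mu\mu^{-1-\gamma}\le1/(16\mu)$, and by continuity this holds on all of $J$. This is (4.1). The other claims follow by repeating (4.2) for $X^\mu$. $\square$

The next lemma says that, relative to a ray from $E_\mu$, all rays within distance $O(1/\mu)$ move almost freely.

**Lemma 5.** *Fix $b_*\ge1$ and let $c_0$ be small in terms of $b_*$. Let $\rho\in E_\mu$ and $[t_1,t_1+\tau']\subset J$. Write the rays of $F^\mu$ as*

$$X^\mu(t;\rho)+\mu^{-1}Y(\sigma;\eta,\zeta),\qquad t=t_1+\tau'\sigma,\qquad Y(0)=\eta,\quad \partial_\sigma Y(0)=\zeta.$$

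*Then for $0\le\sigma\le1$, $|\eta|_\infty,|\zeta|_\infty\le b_*$ and all $\beta$,*

$$|\partial^\beta_{\eta,\zeta}(\partial_\sigma Y-\zeta)|\le C_{\beta,b_*}\,c_0.$$

*Proof.* Put

$$I(\sigma,y)=\mu\tau'\int_{t_1}^t\big(F^\mu(r,X^\mu+y/\mu)-F^\mu(r,X^\mu)\big)\,dr.$$

Then $I(\sigma,0)=0$. For $\beta\neq0$, Lemma 4 and (2.3) give

$$|\partial_y^\beta I|\le C_\beta\sum_{\nu\le\mu}\tau a_\nu(\nu/\mu)^{|\beta|-1}\nu^{-\gamma}\langle y\rangle^n\le C_\beta c_0\langle y\rangle^n.$$

The ray equation reads $\partial_\sigma^2Y=(\partial_\sigma I)(\sigma,Y)$. In terms of $Z=\partial_\sigma Y-I(\sigma,Y)$ it becomes

$$\partial_\sigma Y=Z+I(\sigma,Y),\qquad \partial_\sigma Z=-\nabla_yI(\sigma,Y)\big(Z+I(\sigma,Y)\big).$$

On bounded sets, this system differs from $\partial_\sigma Y=Z$, $\partial_\sigma Z=0$ by $O(c_0)$ in every $C^k$ norm in $(Y,Z)$. The claim follows from Gronwall's inequality for the system and its variational equations. $\square$

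### 4.2 Averaging along the Smoothed Rays

**Lemma 6.** *Let $\nu\ge\mu^{1+\gamma}$, and let $g\in L^2(J\times\mathbb R^n)$ have spatial frequencies in $\{\nu/2\le|k|\le2\nu\}$. Let $E=E_\mu\cap\{|p|\le R\}$. Then*

$$\int_E\sup_{t\in J}\Big|\int_{t_0}^tg(r,X^\mu(r;\rho))\,dr\Big|^2d\rho\le C\,\frac{\log^2(2\mu)}{\mu}\,\|g\|^2_{L^2(J\times\mathbb R^n)}.$$

*Proof.* We give the set of rays of $F^\mu$ the Liouville measure, which can be computed at any time. Let $J'\subset J$ be an interval of length $\tau'$. Let $\mathcal E(J',b)$ be the set of rays whose data $(x,p)$ at the left endpoint of $J'$ satisfy

$$|x-x^0|_\infty\le b/\mu,\qquad |p-p^0|_\infty\le b/\max(1,\mu\tau'),$$

where $(x^0,p^0)$ are the data, at that time, of some ray from $E$. Define

$$Q(J',b)=\int_{\mathcal E(J',b)}\Big|\int_{J'}g(r,X^\mu)\,dr\Big|^2d\rho,$$

and write $\|g\|_{J'}$ for the norm in $L^2(J'\times\mathbb R^n)$.

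Set $b_0=0$, $b_{i+1}=2b_i+5$ and $k_0=\lceil2/\gamma\rceil$. We use Lemma 5 with $b_*=b_{k_0}$. For $b\le b_*$ the rays in $\mathcal E(J',b)$ have bounded momenta. By (2.1) and the Cauchy–Schwarz inequality,

$$Q(J',b)\le C\mu^{-1}\|g\|_{J'}^2\qquad\text{if }\tau'\le1/\mu. \tag{4.3}$$

If $\tau'>1/\mu$, divide $J'$ into $m=\lceil\mu^{\gamma/2}\rceil$ equal parts $J'_i$. We claim that, when $2b+5\le b_*$,

$$Q(J',b)\le3\sum_{i=1}^mQ(J_i',2b+5)+C\mu^{-1}\|g\|^2_{J'}. \tag{4.4}$$

At the left endpoint of $J'$, take a smooth partition of unity $\varphi_l(x,p)=\varphi((\mu x,\mu\tau'p)-l)$, $l\in\mathbb Z^{2n}$, with $\varphi\ge0$ supported in $[-1,1]^{2n}$. Let $w$ be the sum of those $\varphi_l$ whose supports meet $\mathcal E(J',b)$. Then $w=1$ on $\mathcal E(J',b)$. In the coordinates of Lemma 5 around a suitable ray from $E$, each of these $\varphi_l$ is supported in $|\eta|_\infty,|\zeta|_\infty\le b+2$. That lemma shows that $w$ is supported in $\mathcal E(J_i',2b+5)$ for every $i$.

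Now expand

$$\int w\,\Big|\sum_i\int_{J_i'}g(r,X^\mu)\,dr\Big|^2d\rho.$$

The pairs with $|i-i'|\le1$ give the first term in (4.4). The other pairs involve times $r,r'$ whose rescaled values satisfy $|\sigma-\sigma'|\ge1/m$. On the support of one $\varphi_l$, change variables to

$$\eta'=Y(\sigma),\qquad \zeta'=\frac{Y(\sigma')-Y(\sigma)}{\sigma'-\sigma}.$$

By Lemma 5, this map differs on a cube from the linear map $(\eta+\sigma\zeta,\zeta)$ by $O(c_0)$ in each $C^k$ norm. It is therefore a diffeomorphism onto its image, and its inverse has uniformly bounded derivatives.

The position at time $r$ does not depend on $\zeta'$. The position at time $r'$ is a fixed point plus $\mu^{-1}(\eta'+(\sigma'-\sigma)\zeta')$. Let $N=\lceil1/\gamma\rceil$ and write $g=\nu^{-2N}\Delta^N\tilde g$, so that $\|\tilde g(r')\|\le C\|g(r')\|$. Integrating by parts $2N$ times in $\zeta'$ gives

$$\Big|\int\varphi_l\,g(r,X^\mu(r))\,\overline{g(r',X^\mu(r'))}\,d\rho\Big|\le C\Big(\frac{m\mu}{\nu}\Big)^{2N}\int_{\operatorname{supp}\varphi_l}|g(r,X^\mu(r))|\,|\tilde g(r',X^\mu(r'))|\,d\rho.$$

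Here $(m\mu/\nu)^{2N}\le(2\mu^{-\gamma/2})^{2N}\le C/\mu$. The supports have bounded overlap, so by (2.1) the sum over $l$ is at most $C\mu^{-1}\|g(r)\|\,\|g(r')\|$. Integration in $r$ and $r'$ proves (4.4).

Since $m^{k_0}\ge\mu$, at most $k_0$ applications of (4.4) lead to the case (4.3). The number $k_0$ does not depend on $\mu$. Hence

$$Q(J',0)\le C\mu^{-1}\|g\|_{J'}^2\qquad\text{for every interval }J'\subset J. \tag{4.5}$$

It remains to take the supremum in $t$. Write $[t_0,t]$ as a union of dyadic subintervals of $J$, at most one from each generation $0,\dots,\log_2\mu$, and a remainder of length at most $1/\mu$. In each generation, bound the largest integral by the square root of the sum of the squares, and apply (4.5). The square of the remainder is at most $\mu^{-1}\int_J|g(r,X^\mu)|^2dr$, to which (2.1) applies. $\square$

### 4.3 Proof of Theorem 4

Define

$$G_J^2=\sum_\nu\mathbf 1_{E_{\nu/2}}\,a_\nu^2.$$

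Let $I(t,y)=\int_{t_0}^tF_\nu(r,X^{\nu^*}+y)\,dr$. From $I=\chi(D_y/2\nu)I$ and the Cauchy–Schwarz inequality,

$$a_\nu^2\le C\nu^{2+2\gamma}\int\sup_{t\in J}|I(t,y)|^2\,\langle\nu y\rangle^{-2n}\nu^n\,dy.$$

For each $y$ apply Lemma 6 to $g=F_\nu(\cdot,\cdot+y)$ with $\mu=\nu^*$, noting that $E_{\nu/2}\subset E_{\nu^*}$. For the finitely many $\nu$ with $\nu^*=\frac12$, use (2.1) instead. Since $1/(1+\gamma)>1-\gamma$, we obtain

$$\int_{E_{\nu/2}\cap\{|p|\le R\}}a_\nu^2\,d\rho\le C\nu^{2+2\gamma-\frac1{1+\gamma}}\log^2(2\nu)\,\|F_\nu\|^2_{L^2(J\times\mathbb R^n)}\le C\nu^{1+3\gamma}\|F_\nu\|^2_{L^2(J\times\mathbb R^n)}.$$

As $1+3\gamma=2\alpha$, summation over $\nu$ gives (2.5).

Suppose that $\tau G_J(\rho)\le c_0$. If $\rho\in E_{\nu/2}$, then $a_\nu\le G_J$, and so $\rho\in E_\nu$. By induction, $\rho$ lies in every $E_\nu$ and $a_\nu\le G_J$ for all $\nu$. By Lemma 4, $X^\mu$ converges to a curve $X$ with

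$$\|X-X^\mu\|_J\le C\mu^{-1-\gamma},\qquad \|X-X^{\nu^*}\|_J\le1/\nu.$$

Lemma 1 now gives part 1. Part 2 follows from Lemma 5 on the whole of $J$, with $|\beta|=1$. $\square$

## 5. Sharpness of the Thresholds

Both examples consist of infinitely many thin screens across the direction $e_1$. A ray meets the finer screens first.

### 5.1 Loss of the Gaussian Shape: Proof of Theorem 3(a)

Let $d_j=2^{-j}$ and $\tau_j=d_j/8$ for $j\ge1$. Take a real $b\in C_0^\infty(-1,1)$ equal to one on $[-\frac12,\frac12]$. Let $\kappa(x_2,\dots,x_n)$ be a smooth cutoff equal to one on the unit ball. Put

$$V=\kappa\sum_jW_j,\qquad W_j=\lambda_j^{-3/2}\tau_j^{-1/2}\,b\Big(\frac{x_1-d_j}{\tau_j}\Big)\cos\Big(\lambda_jx_2+\frac{\lambda_j(x_1-d_j)^2}{2\tau_j}\Big),\qquad \varepsilon_j=\lambda_j^{-2}.$$

We choose the $\lambda_j$ inductively, each very large in terms of $j$ and the earlier ones. Since $\|W_j\|_{C^s}\le C\tau_j^{-1/2}\lambda_j^{s-3/2}$, we can arrange that

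- $V\in C^s$ for all $s<3/2$, and hence $V\in H^s$ for all $s<3/2$;
- $\|\nabla V\|_\infty\le\frac1{10}$;
- $\sum_{i>j}\|W_i\|_\infty\le\varepsilon_j^2$.

Fix $j$ and drop it from the notation. Below, $o(1)$ means a quantity that tends to zero as $\lambda\to\infty$, uniformly for $\rho\in K$, with $j$ and the earlier screens fixed.

Let $X=z+tp$, and let $t_\pm<2$ be the times at which $X_1=d\pm2\tau$. Use the transformation $W_t$ of Section 3.1 along this free ray, with $\ell=1/\lambda=\sqrt\varepsilon$, and set

$$\Theta(t,y)=\frac1\varepsilon\int_{-\infty}^tW_j(X(r)+y/\lambda)\,dr.$$

With $m=p_2/p_1$, $q=\lambda\tau$ and a real constant $\omega$, a change of variables gives

$$\Theta=\frac1{p_1}\operatorname{Re}\Big[e^{i(\omega+y_2-my_1)}\sqrt q\int_{-\infty}^{(X_1(t)-d)/\tau+y_1/q}b(w)\,e^{iq(mw+w^2/2)}\,dw\Big].$$

By van der Corput's lemma and differentiation, $\Theta$ and its first two $y$-derivatives are bounded uniformly in $j$. For $|y_1|\le q$, $\Theta$ vanishes when $t\le t_-$. Since $|m|\le\frac19$, stationary phase gives, for the same $y$,

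$$\Theta(t_+,y)=\sqrt{2\pi}\,p_1^{-1}\cos(y_2-my_1+\omega')+o(1).$$

Insert $\psi=e^{it\Delta/2}\psi_0$ into the identity (3.1) for the potential $W_j$. The residual is $o(1)$ before $t_-$ and $O(1)$ on $[t_-,t_+]$. The difference $V-W_j$ contributes $o(1)$. Indeed, the finer screens are $O(\varepsilon^2)$, and up to time $t_+$ the rest is supported at distance at least $\tau$ from $X(t)$. Therefore

$$U(t_+)g_\rho=W_{t_+}\phi+O(\tau)+o(1),\qquad \phi(y)=e^{-i\sqrt{2\pi}\,p_1^{-1}\cos(y_2-my_1+\omega')}\,\psi(t_+,y),$$

where the constant in $O(\tau)$ is independent of $j$.

Every Gaussian $f=e^Q$ satisfies $f(y+3h)f(y+h)^3=f(y+2h)^3f(y)$. This identity passes to $L^2$ limits for almost all $(y,h)$. It fails for $\phi$, because the third differences of the cosine do not vanish identically. As $p$, $\omega'$ and $t_+$ vary, the functions $\phi$ stay in a compact family of this form. So their distance to the set of Gaussians is at least a constant $2c>0$, independent of $j$.

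After $t_+$, follow the ray of the smooth potential $\kappa\sum_{i<j}W_i$. It has $\dot X_1\ge\frac12$, so it stays away from screen $j$. For a fixed smooth potential, a wave packet with Schwartz profile evolves, up to $O(\sqrt\varepsilon)$ in $L^2$, by a phase space translation, a scalar phase and a metaplectic operator acting on the profile [9]. The screens $i\ge j$ again contribute $o(1)$. These three operations are unitary and map the set of Gaussians onto itself.

The distance from $U(2)g_\rho$ to the Gaussians is thus at least $2c-C\tau_j-o(1)$. Choose $\lambda_j$ so that the last term is below $1/j$, and discard finitely many $\varepsilon_j$. $\square$

### 5.2 Splitting of Rays: Proof of Theorem 3(b)

The construction is a discrete counterpart of the non-uniqueness for second order stochastic equations in [16]. Take $b\in C_0^\infty(0,1)$ with $b\ge0$ and $\int b=1$. Take $\varphi\in C_0^\infty(-1,1)$ equal to one on $[-\frac34,\frac34]$. For $j>j_0$, with $j_0$ large, put $\lambda=2^j$, $N=j^8$ and

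$$f_j(x_1,x_2)=\sum_{k=0}^{N-1}\sum_{l\in\mathbb Z}\omega_{jkl}\;b\big(\lambda(x_1-1/j)-k\big)\,\varphi(\lambda x_2-l),$$

where the $\omega_{jkl}$ are independent uniform signs. Screen $j$ consists of $N$ layers of width $1/\lambda$, and different screens are disjoint. Let $\kappa(x)$ be a smooth cutoff equal to one on a large ball, and set

$$F=\kappa\sum_{i>j_0}f_i\,e_2,\qquad F^{(j)}=\kappa\sum_{j_0<i\le j}f_i\,e_2.$$

The force $F$ is bounded, and $\|\kappa f_j\|^2_{H^\alpha}\le Cj^82^{(2\alpha-1)j}$ for $0\le\alpha\le1$. So $F\in H^\alpha$ for all $\alpha<1/2$. Let $S^{(j)}$ be the flow of the smooth force $F^{(j)}$.

*Growth of separations.* Along a ray starting in or near $K$, the coordinate $w=x_2$ satisfies $w''=p_1^{-2}\sum_i f_i(x_1,w)$ as a function of $x_1$. For large $j_0$ its slope stays below $\frac15$ in modulus.

Consider two rays $w,\tilde w$ with the same $p_1$, and suppose that $|w-\tilde w|\ge10/\lambda$ at $x_1=1/j$. Condition on the screens already crossed. Let $w^0,\tilde w^0$ be the tangent lines at $1/j$. Inside the screen, the rays deviate from these lines by $O(N^2/\lambda^2)$. Hence at $x_1=1/(j-1)$

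$$w-\tilde w=w^0-\tilde w^0+\sum_{k,l}\omega_{jkl}\,c_{kl}+O(N^3/\lambda^2),$$

where

$$c_{kl}=p_1^{-2}\int\Big(\frac1{j-1}-x_1\Big)\,b\big(\lambda(x_1-1/j)-k\big)\big(\varphi(\lambda w^0-l)-\varphi(\lambda\tilde w^0-l)\big)\,dx_1.$$

The affine function $\lambda(w^0-\tilde w^0)$ starts with modulus at least $10$. Its modulus is therefore below $2$ only on an interval that covers at most a third of the screen. At least $N/2$ layers avoid this interval. In such a layer, let $l$ be the integer nearest to the initial value of $\lambda w^0$. Then $\varphi(\lambda w^0-l)=1$ and $\varphi(\lambda\tilde w^0-l)=0$ throughout the layer, so $c_{kl}\ge cj^{-2}/\lambda$.

We use Erdős's form of the Littlewood–Offord inequality [13]. If $m$ coefficients of a sum with independent uniform signs have modulus at least $d$, the sum lies in a given interval of length $h$ with probability at most $C(1+h/d)m^{-1/2}$. With $h=C/\lambda$, it follows that $|w-\tilde w|\ge10\cdot2^{-(j-1)}$ at $x_1=1/(j-1)$, except with probability $Cj^2N^{-1/2}=Cj^{-2}$.

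Choose $j_0$ so that these probabilities sum to at most $\frac12$. Let $h_j$ be the translation by $10\cdot2^{-j}e_2$ in position. Beyond $x_1=1/j_0$ the motion is free, so

$$\mathbb E\int_K\big|S_T^{(j)}(\rho+h_j)-S_T^{(j)}(\rho)\big|^2d\rho\ge c>0\qquad\text{for all }j>j_0.$$

The integrals are uniformly bounded. By dominated convergence there is a choice of signs for which they do not tend to zero, and we fix it. Translations are equicontinuous on compact subsets of $L^2$. Hence for some $\psi\in C_0^\infty(\mathbb R^{2n})$, a coordinate function times a cutoff, the sequence $\psi\circ S_T^{(j)}$ is not precompact in $L^2$.

*Two solutions.* We finish with a compactness argument in the spirit of [6]. A subsequence of $\psi\circ S_T^{(j)}$ converges weakly, but not strongly, to a bounded, compactly supported function $f_0$. All its terms have norm $\|\psi\|$, so $\|f_0\|<\|\psi\|$. The functions

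$$\psi\circ S_T^{(j)}\circ(S_t^{(j)})^{-1}\qquad\text{and}\qquad f_0\circ(S_t^{(j)})^{-1}$$

solve (1.4) with force $F^{(j)}$. They are uniformly bounded, have a common compact support, and are weakly equicontinuous in time. Since $F^{(j)}\to F$ in $L^1$, a further subsequence converges weakly, at every time, to two solutions of (1.4) with force $F$ and initial value $f_0$. At time $T$ the first equals $\psi$, while the second has norm at most $\|f_0\|<\|\psi\|$. $\square$

## 6. Concluding Remarks

A Gaussian beam needs only the time integral of the Hessian of the potential along its ray. Along almost every ray, this integral exists with almost half a derivative less than the Hessian itself requires. As a result, rays, beams and superpositions remain valid for Lipschitz potentials with more than $3/2$ derivatives in $L^2$. Below that level a beam can lose its shape, and below the corresponding level for forces the rays can split.

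Three questions are not settled here. The first is the endpoint $s=3/2$, where the number of iterations in Lemma 6 is no longer bounded. The second is the optimal rate in Theorem 1. The third is the extension to the acoustic wave equation and the other hyperbolic equations of [21], whose ray systems are not of the form (1.2).
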